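# Asymptotics of the ground state energy of large quantum dots in the quantum Hall regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the second term of the ground state energy of $N$ trapped planar electrons in a magnetic field proportional to $N$. It has order $N^{3/2}$ and is the integral of the energy of the Coulomb gas in a partly filled Landau level, taken at the local Thomas–Fermi filling factor. It is always strictly below the Dirac term. We also identify the local limits of ground states, and prove that the Coulomb gas in a Landau level has a thermodynamic limit.

## 1. Introduction

For heavy molecules in a strong magnetic field, Ivrii [Iv] subtracts the magnetic Thomas–Fermi energy and splits the rest into a trace term, a Coulomb $\mathsf D$-term and an indirect term. The gap between the upper and lower estimates then controls the ground state. We apply this scheme to two-dimensional quantum dots.

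### 1.1. Framework

Let $\mathfrak h=L^2(\mathbb R^2,\mathbb C^2)$. On $\bigwedge^N\mathfrak h$ consider
$$
\mathbf H_N=\sum_j\Big((i\nabla_j-A(x_j))^2+gB\sigma_{3,j}+NV(x_j)\Big)+\sum_{j<k}|x_j-x_k|^{-1},\tag{1.1}
$$
where $A(x)=\frac B2(-x_2,x_1)$ and $B=bN$. The numbers $b>0$ and $g\in\mathbb R\setminus\mathbb Z$ are fixed. The potential $V\in C^2$ is non-negative, tends to $+\infty$ at infinity, and is polynomially bounded.

Let $H_0$ be the one-particle operator with $B=1$ and $V=0$. Its Landau levels $2l+1\pm g$ are distinct, and we enumerate them as $\Lambda_0<\Lambda_1<\dots$, with projectors $\Pi_n$. Each level has a definite spin, and
$$
|\Pi_n(y,z)|=|\Pi_n(y-z)|=(2\pi)^{-1}\big|L_l(\tfrac12|y-z|^2)\big|e^{-|y-z|^2/4},
$$
where $L_l$ is a Laguerre polynomial. Spinless electrons are treated identically.

### 1.2. Problems to consider

Let $\mathsf E_N=\inf\operatorname{Spec}\mathbf H_N$. Its leading term, of order $N^2$, is due to Lieb, Solovej and Yngvason [LSY]. We address three further problems:

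(a) Find the next term of $\mathsf E_N$.

(b) Describe ground states on the scale of the magnetic length $B^{-1/2}$.

(c) Show that the energy per unit area of the Coulomb gas in one Landau level is well defined.

### 1.3. Magnetic Thomas–Fermi theory

Put
$$
f_n(\nu)=\min\big(1,(\nu-n)_+\big),\qquad \tau(\nu)=\sum_n\Lambda_nf_n(\nu),\qquad P(w)=\sum_n(w-\Lambda_n)_+,
$$
and $\mathsf D(\rho,\rho')=\iint|x-y|^{-1}\rho(x)\rho'(y)\,dxdy$. Let $\mathcal E^{\rm TF}$ be the minimum of
$$
\frac{b^2}{2\pi}\int\tau(2\pi\rho/b)\,dx+\int V\rho\,dx+\frac12\mathsf D(\rho,\rho)\qquad\text{over }\rho\ge0,\ \int\rho=1.\tag{1.2}
$$
By [LSY], $\mathsf E_N=N^2\mathcal E^{\rm TF}+o(N^2)$. From now on $\rho$ is the minimizer, and $\nu(x)=2\pi\rho(x)/b$ is the *filling factor*.

### 1.4. Main results sketched and plan of the paper

The Coulomb energy of electrons in a background $s\ge0$ is
$$
J(s)=\sum_{j<k}|y_j-y_k|^{-1}-\sum_j(s*|\cdot|^{-1})(y_j)+\tfrac12\mathsf D(s,s).\tag{1.3}
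$$
Restrict the electrons to the $n$-th level, and let $s=f/2\pi$ on a large domain, with $0\le f\le1$. The minimal energy per unit area of the neutral system has a limit $\varepsilon_n(f)$ (Theorem 6.2). This is the energy studied in the theory of the fractional quantum Hall effect.

Put $X_{mn}=\int\operatorname{tr}\big(\Pi_m(y,0)\Pi_n(0,y)\big)|y|^{-1}dy$, and for $n\le\nu\le n+1$ let
$$
e(\nu)=\varepsilon_n(\nu-n)-(\nu-n)\sum_{m<n}X_{mn}-\frac12\sum_{m,m'<n}X_{mm'}.\tag{1.4}
$$
Our main result, Theorem 5.4, is
$$
\boxed{\ \mathsf E_N=N^2\mathcal E^{\rm TF}+B^{3/2}\int e(\nu(x))\,dx+o(N^{3/2}).\ }\tag{1.5}
$$

Section 2 treats the Thomas–Fermi theory, and Section 3 the gas in one level. Section 4 contains the one-particle estimates. We prove (1.5) in Section 5 and solve problems (b) and (c) in Section 6. The Appendix fixes our notation for fermionic states, in particular the density matrix $\gamma$ and the connected two-body part $\kappa$.

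## 2. Magnetic Thomas–Fermi theory

### 2.1. Existence and properties

The functional (1.2) is strictly convex. We use the following result of [LSY].

**Proposition 2.1.** *The minimizer exists and is unique. There is $\mu\in\mathbb R$ such that, with $w=b^{-1}(\mu-V-\rho*|x|^{-1})$, almost everywhere*
$$
f_n(\nu)=1\ \text{ if } w>\Lambda_n,\qquad f_n(\nu)=0\ \text{ if } w<\Lambda_n.\tag{2.1}
$$
*Equivalently, $\tau(\nu)-w\nu=-P(w)$.*

**Proposition 2.2.** *(i) The function $\nu$ is bounded and compactly supported. The function $w$ is continuous, belongs to $H^1_{\rm loc}$, and tends to $-\infty$.*

*(ii) The set $\{\nu\notin\mathbb Z\}$ has positive measure.*

*Proof.* (i) We have $w\le b^{-1}(\mu-V)$, so the statement on $\nu$ follows from (2.1). Hence $\rho*|x|^{-1}$ is continuous. Its gradient is a multiple of the Riesz transform of $\rho$ and lies in $L^2$.

(ii) Let the subscript $h$ denote translation by $h$, $|h|\le1$. By (2.1), $(w-w_h)(\rho-\rho_h)\ge0$. Integration gives
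$$
\mathsf D(\rho-\rho_h,\rho-\rho_h)\le\int\rho\,(V_h+V_{-h}-2V)\,dx\le C|h|^2.
$$
So $\nu\in H^{1/2}$, and $\|\nu-\nu_h\|_2^2=o(|h|)$.

Testing $\nu-\nu_h$ against $x\cdot h/|h|$ shows that $\|\nu-\nu_h\|_1\ge c|h|$. For integer-valued $\nu$ we would have $\|\nu-\nu_h\|_2^2\ge\|\nu-\nu_h\|_1$, a contradiction. ∎

### 2.2. Reduction

Let $\lambda=B^{1/2}$ and $y=\lambda x$. Put $w_\lambda(y)=w(y/\lambda)$ and $s_\lambda(y)=\nu(y/\lambda)/2\pi$, so that $\int s_\lambda=N$.

Substitute $V=\mu-bw-\rho*|x|^{-1}$ into (1.1) and (1.2). Proposition 2.1 gives
$$
\mathcal E^{\rm TF}=\mu-\tfrac12\mathsf D(\rho,\rho)-\frac{b^2}{2\pi}\int P(w)\,dx.
$$
Therefore $\lambda^{-1}(\mathbf H_N-N^2\mathcal E^{\rm TF})$ is unitarily equivalent to the $N$-particle part of
$$
\mathcal H=\lambda\mathcal T+J(s_\lambda),\qquad \mathcal T=\sum_j(H_0-w_\lambda)_j+\frac1{2\pi}\int P(w_\lambda)\,dy.\tag{2.2}
$$
We regard $\mathcal H$ as a form on Fock space, with number operator $\mathcal N$.

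Let $v_t(y)=e^{-t^2|y|^2}$, so that $|y|^{-1}=2\pi^{-1/2}\int_0^\infty v_t\,dt$. Define $J_t$ by (1.3) with $v_t$ in place of the Coulomb kernel. Since $v_t$ is both positive definite and positive,
$$
J_t(s)\ge-\mathcal N\min\big(\tfrac12,\ \pi\|s\|_\infty t^{-2}\big),\qquad J(s)\ge-C\|s\|_\infty^{1/2}\mathcal N.\tag{2.3}
$$

## 3. Electron gas in one Landau level

### 3.1. Framework and existence

Fix $n$ and write $\Pi=\Pi_n$. Let $k_y=k^n_y=\Pi(\cdot,y)$, taken with the spin of the level. Then $\|k_y\|^2=1/2\pi$ and $\int|k_y\rangle\langle k_y|\,dy=\Pi$.

The magnetic translations $U_a$, $a\in\mathbb R^2$, commute with $H_0$ and act irreducibly on $\operatorname{Ran}\Pi$. A state invariant under all $U_a$ is called *stationary*. By irreducibility, a stationary state $\omega$ over $\operatorname{Ran}\Pi$ has $\gamma=f\Pi$. We call $f\in[0,1]$ its *filling*.

Put $C_\omega(y-z)=\kappa(k_y,k_z;k_y,k_z)$. By (A.1), the function $C_\omega+f(1-f)|\Pi|^2$ is the covariance of $\mathsf n(k_y)$ and $\mathsf n(k_z)$. It is continuous and positive definite, so it equals $\int e^{ip\cdot y}dS(p)$ for a finite measure $S\ge0$. Define
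$$
c(\omega)=\pi^{-1/2}\int_0^\infty\Big(\int v_tC_\omega\,dy\Big)dt=\pi\int\frac{dS(p)}{|p|}-\frac12f(1-f)X_{nn}.\tag{3.1}
$$
The value $+\infty$ is allowed. Let $c_n(f)$ be the infimum of $c(\omega)$ over stationary states with filling $f$.

**Proposition 3.1.** *(i) The infimum is attained.*

*(ii) Let $\omega$ have filling $f$, and let $f'\in(1-\delta)f+\delta[0,1]$ with $0<\delta<1$. There is a stationary state with filling $f'$ and connected part $(1-\delta)^2\kappa_\omega$.*

*(iii) The function $c_n$ is continuous on $[0,1]$.*

*(iv) We have $c_n(0)=c_n(1)=0$, and $c_n(f)<0$ for $0<f<1$.*

*Proof.* (i) Stationary states form a weak-$*$ compact set. The inner integral in (3.1) is weak-$*$ continuous and at least $-\int v_t|\Pi|^2$. By Fatou's lemma, $c$ is lower semicontinuous. Hence the infimum is attained, and $c_n$ is lower semicontinuous.

(ii) Write $f'=(1-\delta)f+\delta f''$. Take the product of $\omega$ and the quasi-free state with $\gamma=f''\Pi$. Pull it back by the isometry $u\mapsto(\sqrt{1-\delta}\,u,\sqrt\delta\,u)$.

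(iii) Quasi-free states show that $c_n\le0$, and (3.1) gives $c_n\ge-X_{nn}/8$. By (ii), $c_n(f')\le(1-\delta)^2c_n(f)$ on a neighbourhood of $f$ in $[0,1]$. So $c_n$ is also upper semicontinuous.

(iv) If $f=0$ or $1$, then $\kappa=0$. Otherwise let $\alpha=\frac12\min(f,1-f)$ and average, over $\vartheta\in[0,2\pi]$, the quasi-free states with
$$
\gamma=\big(f+\alpha e^{i\vartheta}U_a+\alpha e^{-i\vartheta}U_a^*\big)\Pi.
$$
A translation only shifts $\vartheta$, so the average is stationary. For it,
$$
C_\omega(y)=\alpha^2\Big(2|\Pi(a)|^2\cos(a^\perp\!\cdot y)-|\Pi(y+a)|^2-|\Pi(y-a)|^2\Big).
$$
Hence
$$
c(\omega)=\alpha^2\Big(2\pi|a|^{-1}|\Pi(a)|^2-\int|\Pi(y+a)|^2|y|^{-1}dy\Big).
$$
As $|a|\to\infty$, the first term is exponentially small, while the integral is asymptotic to $(2\pi|a|)^{-1}$. So $c(\omega)<0$ for large $|a|$. ∎

We take $\varepsilon_n(f)=c_n(f)-\frac12f^2X_{nn}$ as the definition of $\varepsilon_n$; Theorem 6.2 will identify it with the limit in Section 1.4. Then (1.4) becomes
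$$
e(\nu)=-\frac12X(\nu)+\sum_nc_n(f_n(\nu)),\qquad X(\nu)=\sum_{m,n}f_m(\nu)f_n(\nu)X_{mn}.\tag{3.2}
$$
The first term, $-\frac12X(\nu)$, is the *Dirac term*: the exchange energy of the homogeneous quasi-free state.

### 3.2. Cut-off

The Gaussian decay of the kernel of $\Pi$ gives
$$
\|[\phi,\Pi]\|_{\rm HS}^2\le C\iint|\phi(y)-\phi(z)|^2|\Pi(y-z)|\,dydz\le C'\|\nabla\phi\|_2^2.\tag{3.3}
$$
In two dimensions the right-hand side does not change under dilations of $\phi$.

**Proposition 3.2.** *Let $\omega$ be stationary with $c(\omega)<\infty$. Let $\chi\in C_0^\infty$ be real, and put $\chi_L=\chi(\cdot/L)$, $u_y=\Pi\chi_Lk_y$ and $C_L(y,z)=\kappa(u_y,u_z;u_y,u_z)$. Then*
$$
\limsup_{L\to\infty}\frac1{2L^2}\iint\frac{C_L(y,z)}{|y-z|}\,dydz\le c(\omega)\int\chi^4.
$$

*Proof.* Choose an even $\zeta\in C_0^\infty(\{|k|<2\})$ with $0\le\zeta\le1$ and $\zeta=1$ near $0$. Write $|y|^{-1}=v'+v''$, where $\hat v''(k)=2\pi|k|^{-1}\zeta(k/k_0)$. Then $v'\in L^1$.

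*Step 1: short distances.* We have $\int\|u_y-\chi_L(y)k_y\|\,dy\le CL$, and $\kappa$ is a bounded form. Therefore
$$
\frac1{2L^2}\iint v'(y-z)C_L(y,z)\,dydz\to\frac12\int\chi^4\int v'C_\omega\qquad(L\to\infty).
$$
By (3.1), $\frac12\int v'C_\omega\to c(\omega)$ as $k_0\to0$.

*Step 2: long distances.* Let $e_k=e^{ik\cdot y}$ and
$$
Y_k=\int e_k(y)|u_y\rangle\langle u_y|\,dy=\Pi\chi_L\Pi e_k\Pi\chi_L\Pi.
$$
By (A.1), the covariance of $\mathsf n(u_y)$ and $\mathsf n(u_z)$ exceeds $C_L$ by a positive definite kernel. Thus
$$
\iint v''(y-z)C_L(y,z)\,dydz\le(2\pi)^{-2}\int\hat v''(k)\operatorname{Var}(Y_k)\,dk.
$$
With $\Pi^\perp=1-\Pi$ we have
$$
\Pi\chi_L^2e_k\Pi-Y_k=(\Pi\chi_L\Pi^\perp)(\Pi^\perp e_k\chi_L\Pi)+(\Pi\chi_L\Pi e_k\Pi^\perp)(\Pi^\perp\chi_L\Pi).
$$
Use (3.3) and $\|\chi_L[\Pi,e_k]\|_{\rm HS}\le CL|k|$. The trace norm of this difference is at most $C(1+L|k|)$. Consequently, with $h=\chi^2$,
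$$
\operatorname{Var}(Y_k)\le2L^4\int|\hat h(L(p-k))|^2dS(p)+C(1+L|k|)^2.
$$
The function $p\mapsto L^2\int\hat v''(k)|\hat h(L(p-k))|^2dk$ is at most $C|p|^{-1}$, uniformly in $L$. For $p\ne0$ it converges to a constant multiple of $\hat v''(p)$. Since $\int|p|^{-1}dS<\infty$, dominated convergence yields
$$
\limsup_{L\to\infty}L^{-2}\iint v''C_L\le C\int_{|p|\le2k_0}|p|^{-1}dS(p)+Ck_0^3.
$$
The right-hand side tends to $0$ with $k_0$. ∎

## 4. Applying semiclassical methods

### 4.1. Heuristics

This subsection is not used in the proofs.

The dot contains about $\lambda^2$ electrons, and we expect $J$ to have size $\lambda^2$. Since $\mathcal T$ enters (2.2) with a factor $\lambda$, we need it up to $o(\lambda)$.

In [Iv], the Thomas–Fermi equation provides a weak non-degeneracy of the potential. Here it does the opposite: by (2.1) and Proposition 2.2(ii), $w$ equals a Landau level on a set of positive measure. On that set the trace term fixes the occupation of all levels but one, and the remaining level is left to minimize $J$.

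### 4.2. Trace term

Let $\tilde w=\max(w,\Lambda_0-1)$. Choose $M$ with $\Lambda_{M+1}\ge\sup w+1$, and put $\Pi_>=\sum_{n>M}\Pi_n$. For a state with density matrix $\gamma$ let $m_n(y)=2\pi\langle k^n_y,\gamma k^n_y\rangle\in[0,1]$ and
$$
T_0=\frac1{2\pi}\sum_{n\le M}\int|\Lambda_n-\tilde w_\lambda|\,\big|m_n-\mathbf 1_{\{w_\lambda>\Lambda_n\}}\big|\,dy+\operatorname{Tr}\Pi_>\gamma.
$$

**Proposition 4.1.** *For large $\lambda$, every state of finite energy satisfies*
$$
\langle\mathcal T\rangle\ge\tfrac12T_0-C-e^{-c\lambda}\operatorname{Tr}\gamma.\tag{4.1}
$$

*Proof.* Replacing $w$ by $\tilde w$ lowers $\mathcal T$ and leaves $P(w)$ unchanged. The function $\tilde w$ is uniformly continuous, and $\|\nabla\tilde w_\lambda\|_2$ is finite and independent of $\lambda$.

Split $\gamma$ into blocks by $\Pi_0,\dots,\Pi_M,\Pi_>$. The diagonal blocks and the constant in $\mathcal T$ together contribute at least $T_0$.

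An off-diagonal block $\Pi_n\gamma\Pi_\beta$, with $n\le M$, contributes $-\operatorname{Tr}\big([\tilde w_\lambda,\Pi_n]\Pi_n\gamma\Pi_\beta\big)$. By the Cauchy inequality and (3.3), this is at most $CI^{1/2}$ in absolute value, where
$$
I=\iint|\Pi_n(y-z)|\,|(\Pi_n\gamma\Pi_\beta)(y,z)|^2\,dydz.
$$
If $\Pi_\beta=\Pi_>$, then $I\le\operatorname{Tr}\Pi_>\gamma\le T_0$.

Now let $\beta\le M$, $\beta\ne n$. Pairs with $|y-z|>\lambda^{1/2}$ contribute at most $e^{-c\lambda}\operatorname{Tr}\gamma$ to $I$. Let $d$ be the least distance between levels. For the remaining pairs and large $\lambda$,
$$
|\Lambda_n-\tilde w_\lambda(y)|\ge d/3\qquad\text{or}\qquad|\Lambda_\beta-\tilde w_\lambda(z)|\ge d/3.
$$
Since $\gamma^2\le\gamma$ and $\Pi_\beta k_y^n=0$,
$$
\int|(\Pi_n\gamma\Pi_\beta)(y,z)|^2dz=\|\Pi_\beta\gamma k^n_y\|^2\le\frac1{2\pi}m_n(y)(1-m_n(y)).
$$
The same holds with $(n,y)$ and $(\beta,z)$ interchanged. Also $m(1-m)\le\min(m,1-m)$. Hence $I\le CT_0+e^{-c\lambda}\operatorname{Tr}\gamma$.

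There are finitely many blocks, and (4.1) follows. ∎

### 4.3. Semiclassical $\mathsf D$-term and exchange term

Fix $L$ and a real $\chi\in C_0^\infty$ with $\sum_{i\in\mathbb Z^2}\chi(y-i)^2=1$. Put $\chi_i(y)=\chi(y/L-i)$.

Let $\varphi_n=\varphi_{n,\lambda}$, $n\le M$, take values in $[0,1]$. Assume that $\varphi_n(\lambda\,\cdot)$ are supported in a fixed disc and converge in $L^2$ to $f_n(\nu)$. Define
$$
\varphi_{n,i}=L^{-2}\int\chi_i^2\varphi_n,\qquad F_n=\sum_i\varphi_{n,i}\chi_i^2,\qquad\gamma=\sum_{n\le M}\Pi_nF_n\Pi_n.\tag{4.2}
$$
Note that $\operatorname{Tr}\Pi_n\gamma=(2\pi)^{-1}\int\varphi_n$. Let $\rho_\gamma$ be the density of $\gamma$, and put $r=\rho_\gamma-(2\pi)^{-1}\sum_n\varphi_n$.

**Proposition 4.2.** *As $\lambda\to\infty$ with $L$ fixed:*

*(i) $\int w_\lambda r\,dy=o(\lambda)$ and $\mathsf D(r,r)=o(\lambda^2)$;*

*(ii) $\iint|\gamma(y,z)|^2|y-z|^{-1}dydz=\lambda^2\int X(\nu)\,dx+o(\lambda^2)$.*

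*Proof.* (i) For each fixed $h$ we have $\|\varphi_n-\varphi_n(\cdot+h)\|_2=o(\lambda)$, and this norm is at most $C\lambda$ for all $h$.

Let $K$ be a symmetric kernel with $0\le K(y,z)\le Ce^{-c|y-z|^2}$ and $\int K(y,z)\,dz=1$. Then $\|(1-K)\varphi_n\|_2=o(\lambda)$, and
$$
|\langle\phi,(1-K)\varphi_n\rangle|=\frac12\Big|\iint K(y,z)\,(\phi(y)-\phi(z))(\varphi_n(y)-\varphi_n(z))\Big|\le o(\lambda)\|\nabla\phi\|_2.
$$
The map $K':\varphi_n\mapsto F_n$ has such a kernel. So does the convolution $K''$ with $2\pi|\Pi_n|^2$, and the density of $\Pi_nF_n\Pi_n$ is $(2\pi)^{-1}K''K'\varphi_n$.

Write $1-K''K'=(1-K'')+K''(1-K')$. We obtain $\|r\|_2+\|r\|_{\dot H^{-1}}=o(\lambda)$. Therefore
$$
\mathsf D(r,r)\le2\pi\|r\|_2\|r\|_{\dot H^{-1}}=o(\lambda^2).
$$
Outside a disc of radius $C\lambda$, $r$ has Gaussian decay. In $\int w_\lambda r$ we may thus replace $w$ by a compactly supported $H^1$ function, and the first claim follows.

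(ii) The squared norm of $\gamma(y,z)-\sum_nf_n(\nu(y/\lambda))\Pi_n(y,z)$ is at most
$$
Ce^{-c|y-z|^2}\sum_n\int e^{-c|y-y'|^2}\big|F_n(y')-f_n(\nu(y/\lambda))\big|^2dy'.
$$
Its integral against $|y-z|^{-1}dydz$ is $o(\lambda^2)$. ∎

## 5. Ground state energy

### 5.1. Lower estimate

Given states $\Psi_\lambda$ on Fock space, let $\omega_{\lambda,x}$ be $\Psi_\lambda$ magnetically translated so that $\lambda x$ becomes the origin.

The CAR algebra over $\mathfrak h$ is separable. Along a subsequence there is therefore a measurable family of states $\omega_x$ such that
$$
\omega_{\lambda,x}(Q)\to\omega_x(Q)\quad\text{weak-}*\text{ in }L^\infty(dx),\ \text{ for every observable }Q.
$$
We call it a *local limit*. Translating $Q$ by $a$ amounts to shifting $x$ by $a/\lambda$, so almost all $\omega_x$ are stationary.

**Proposition 5.1.** *Let $\Psi_\lambda$ have at most $C\lambda^2$ particles, and let $\operatorname{Tr}(1-\Pi')\gamma=o(\lambda^2)$ for a finite sum $\Pi'$ of projectors $\Pi_m$. Suppose that, in almost every $\omega_x$, each level except one, $n(x)$, is full or empty. Then, along the subsequence,*
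$$
\liminf\lambda^{-2}\langle J(s_\lambda)\rangle\ge\int\mathfrak e(x)\,dx.
$$
*Here $\mathfrak e(x)=+\infty$ unless $\omega_x$ has density $\nu(x)/2\pi$. In the latter case*
$$
\mathfrak e(x)=c(\omega_x')-\frac12\int|\gamma_x(y,0)|^2|y|^{-1}dy,
$$
*where $\gamma_x$ is the density matrix of $\omega_x$, and $\omega_x'$ is its restriction to the level $n(x)$.*

*Proof.* Put $s=\nu/2\pi$, and let $s'(x)$ be the density of $\omega_x$. By the Appendix, the pair density of $\omega_x$ is
$$
p_x(y)=s'(x)^2-|\gamma_x(y,0)|^2+C_{\omega'_x}(y).
$$
Fix $t>0$ and consider the three terms of $\lambda^{-2}\langle J_t\rangle$.

*The background term* converges to $\frac12\pi t^{-2}\int s^2$.

*The mixed term.* The densities of $\gamma$ and $\Pi'\gamma\Pi'$ differ by $o(\lambda^2)$ in $L^1$. The latter density, evaluated at $\lambda x$, is bounded and converges weak-$*$ to $s'(x)$. Also $(s_\lambda*v_t)(\lambda x)\to\pi t^{-2}s(x)$ in $L^1$. So this term converges to $-\pi t^{-2}\int ss'$.

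*The pair term.* With $G_z(y)=e^{-2t^2|y-z|^2}$ we have
$$
v_t(y-y')=\frac{4t^2}\pi\int G_z(y)G_z(y')\,dz.
$$
Let $(\psi_\alpha)$ be an orthonormal basis of $\mathfrak h$, and put $u_\alpha=G_0^{1/2}\psi_\alpha$ and
$$
Q_R=\sum_{\alpha,\beta\le R}a^*(u_\alpha)a^*(u_\beta)a(u_\beta)a(u_\alpha).
$$
Since $\sum_{\alpha\le R}|u_\alpha\rangle\langle u_\alpha|\le G_0$,
$$
\Big\langle\sum_{j\ne k}G_z(y_j)G_z(y_k)\Big\rangle\ge\omega_{\lambda,z/\lambda}(Q_R)\ge0.
$$
Integrate over $|z|\le R\lambda$, let $\lambda\to\infty$, and then let $R\to\infty$. By monotone convergence, the lower limit of the pair term is at least $\frac12\iint v_t(y)p_x(y)\,dydx$.

Altogether, $\liminf\lambda^{-2}\langle J_t\rangle\ge\int\mathfrak e_t(x)\,dx$, where
$$
\mathfrak e_t(x)=\frac\pi{2t^2}(s'-s)^2+\frac12\int v_t\big(C_{\omega_x'}-|\gamma_x(\cdot,0)|^2\big)\,dy.
$$
We have $\mathfrak e_t\ge-C\min(1,t^{-2})$ everywhere, and $\mathfrak e_t\ge0$ where $s=0$. By (2.3), Fatou's lemma applies in $t$. Finally, $2\pi^{-1/2}\int_0^\infty\mathfrak e_t\,dt=\mathfrak e$ by (3.1), because $t^{-2}$ is not integrable at $0$. ∎

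**Corollary 5.2.** *Let $\Psi_\lambda$ be $N$-particle states with $\langle\mathcal H\rangle\le C\lambda^2$. For every local limit, Proposition 5.1 applies and $\mathfrak e(x)\ge e(\nu(x))$ almost everywhere. In particular,*
$$
\liminf\lambda^{-2}\langle\mathcal H\rangle\ge\int e(\nu)\,dx.
$$

*Proof.* By (2.3) and (4.1), $T_0\le C\lambda$. Note that $m_n(\lambda x)=2\pi\omega_{\lambda,x}(\mathsf n(k^n_0))$, and pass to the limit in $\lambda^{-2}T_0\to0$. Using stationarity, we find that the level $n$ of $\omega_x$ is full if $\Lambda_n<w(x)$ and empty if $\Lambda_n>w(x)$.

Choose $n(x)$ with $\Lambda_{n(x)-1}<w(x)<\Lambda_{n(x)+1}$, where $\Lambda_{-1}=-\infty$. By (2.1), $n(x)\le\nu(x)\le n(x)+1$.

If $\mathfrak e(x)<\infty$, then $\omega'_x$ has filling $\nu(x)-n(x)$, so $\mathfrak e(x)\ge e(\nu(x))$ by (3.2). It remains to use $\lambda\langle\mathcal T\rangle\ge-C\lambda$. ∎

### 5.2. Upper estimate: general scheme

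Fix $\epsilon>0$. The parameters below are chosen in the order $\delta,\chi,L,K,\eta$, and then $\lambda\to\infty$.

*Step 1: the profile.* The set $\mathcal U=\{f_0(\nu)>0,\ w<\Lambda_0+\eta\}$ has positive measure. Indeed, if $\sup w>\Lambda_0$, it contains, up to a null set, the non-empty open set $\{\Lambda_0<w<\Lambda_0+\eta\}$. Otherwise it carries all of $\nu$.

Let $\theta$ be the multiple of $f_0(\nu)\mathbf 1_{\mathcal U}$ with integral $2\pi$. Put
$$
\varphi_0(y)=f_0(\nu(y/\lambda))-K\lambda^{-1}\theta(y/\lambda),\qquad\varphi_n(y)=f_n(\nu(y/\lambda))\quad(n\ge1).
$$
For large $\lambda$ these satisfy the assumptions of Section 4.3, and $(2\pi)^{-1}\sum_n\int\varphi_n=N-K\lambda$.

*Step 2: the cells.* Let $1/\delta$ be an integer, and choose $\chi$ as in Section 4.3 with $\int\chi^4\ge1-\delta$. For $n\le M$ and $f\in\{0,\delta,2\delta,\dots,1\}$ fix a minimizer of $c$ with filling $f$.

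The intervals $(1-\delta)f+\delta[0,1]$ cover $[0,1]$. So Proposition 3.1(ii) provides a stationary state $\omega_{n,i}$ of filling exactly $\varphi_{n,i}$. Its connected part is $(1-\delta)^2$ times that of a fixed minimizer with $|f-\varphi_{n,i}|\le\delta$. If $\varphi_{n,i}=0$ we take the vacuum. At most $C\lambda^2L^{-2}$ cells are non-empty.

*Step 3: gluing.* Extend $\omega_{n,i}$ to $\mathfrak h$ as its product with the quasi-free state of density matrix $\varphi_{n,i}(1-\Pi_n)$. The extension has density matrix $\varphi_{n,i}\cdot1$ and the same connected part.

Take the product over $i$ of these states on $\bigoplus_i\mathfrak h$, and pull it back by the isometry
$$
\operatorname{Ran}\Pi_n\to\bigoplus_i\mathfrak h,\qquad u\mapsto(\chi_iu)_i.
$$
Finally take the product over $n\le M$, with the vacuum in the higher levels.

The resulting state has the density matrix (4.2). Its connected part is the sum over $n$ and $i$ of the forms $\kappa_{n,i}$, with $\Pi_n\chi_i\Pi_n$ applied to each argument.

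*Step 4: the energy.* By (2.1) and Proposition 4.2(i),
$$
\langle\mathcal T\rangle=\frac{K\lambda}{2\pi}\int(w-\Lambda_0)\theta\,dx-\int w_\lambda r\,dy\le K\eta\lambda+o(\lambda).
$$
Next,
$$
\langle J(s_\lambda)\rangle=\frac12\mathsf D(\rho_\gamma-s_\lambda,\rho_\gamma-s_\lambda)-\frac12\iint\frac{|\gamma(y,z)|^2}{|y-z|}\,dydz+\sum_{n,i}Z_{n,i},
$$
where $Z_{n,i}$ is the Coulomb energy of the corresponding term of the connected part.

The first term is $o(\lambda^2)$ by Proposition 4.2(i), since the perturbation $\theta$ contributes only $O(\lambda)$. The second term is given by Proposition 4.2(ii).

By stationarity, $Z_{n,i}$ is $(1-\delta)^2$ times the quantity $\frac12\iint C_L|y-z|^{-1}$ of Proposition 3.2, for one of finitely many minimizers. Choose $\delta$ small, using the uniform continuity of $c_n$, and then $L$ large. We get
$$
Z_{n,i}\le L^2\big(c_n(\varphi_{n,i})+\epsilon\big)
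$$
for the non-empty cells, and $Z_{n,i}=0$ for the others.

As $\lambda\to\infty$, $\lambda^{-2}L^2\sum_ic_n(\varphi_{n,i})\to\int c_n(f_n(\nu))\,dx$. By (3.2),
$$
\langle\mathcal H\rangle\le\Big(\int e(\nu)\,dx+C\epsilon+K\eta+o(1)\Big)\lambda^2.\tag{5.1}
$$

The mean number of particles is $N-K\lambda$. Its variance is $\operatorname{Tr}\gamma(1-\gamma)$ plus one term for each non-empty cell and level, each $O(L^4)$ because $\kappa$ is bounded. So the variance is at most $C_L\lambda^2$, with $C_L$ independent of $K$ and $\eta$.

### 5.3. Upper estimate: the number of particles

**Proposition 5.3.** *There are $N$-particle states with $\langle\mathcal H\rangle\le\lambda^2\int e(\nu)\,dx+o(\lambda^2)$.*

*Proof.* *Step 1: a reservoir.* Choose $x_0$ with $\Lambda_0-\eta<w(x_0)<\Lambda_0$. It lies at a positive distance from $\operatorname{supp}\nu$. Let $\mathcal K$ be spanned by the first $\lceil2K\lambda\rceil$ angular momentum orbitals of the level $0$, centred at $\lambda x_0$. They are concentrated within distance $O(\lambda^{1/2})$ of this point.

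Restrict the state of Section 5.2 to $\mathcal K^\perp$, and put the vacuum on $\mathcal K$. In each non-empty cell this replaces $\Pi_0\chi_i$ by $(\Pi_0-\Pi_{\mathcal K})\chi_i$. The difference has an $O(\lambda^{-\infty})$ kernel with Gaussian tails, so all the estimates above persist.

*Step 2: a good sector.* By Chebyshev's inequality, $N-2K\lambda\le\mathcal N\le N$ outside an event of probability $O(C_LK^{-2})$. By (2.3) and (4.1), $\mathcal H\ge-C(\lambda+\mathcal N)$. So discarding this event raises the energy by at most $CC_L^{1/2}K^{-1}\lambda^2$.

Choose $K$ large, and then $\eta=\epsilon/K$. By (5.1) there is a state $\Psi'$ with $N-k$ particles, $0\le k\le2K\lambda$, in which $\mathcal K$ is empty and
$$
\langle\mathcal H\rangle\le\Big(\int e(\nu)\,dx+C\epsilon\Big)\lambda^2.
$$
By (4.1) it also satisfies $\langle J(s_\lambda)\rangle\le C\lambda^2$. Let $\rho'$ be its density.

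*Step 3: adding $k$ electrons.* Fill the first $k$ orbitals of $\mathcal K$, and let $\rho_k\le1/2\pi$ be their density. Then $\lambda\mathcal T$ grows by at most $\lambda k(\eta+o(1))\le3\epsilon\lambda^2$.

The new exchange terms are non-positive. So $J$ grows by at most
$$
\mathsf D(\rho_k,\rho'-s_\lambda)+\tfrac12\mathsf D(\rho_k,\rho_k),\qquad\text{where }\mathsf D(\rho_k,\rho_k)\le Ck^{3/2}.
$$
To estimate the first term, apply (2.3) in the state $\Psi'$ to the background $s_\lambda+a\rho_k$, $a\ge1$:
$$
\langle J(s_\lambda)\rangle-a\,\mathsf D(\rho_k,\rho'-s_\lambda)+\tfrac12a^2\mathsf D(\rho_k,\rho_k)\ge-Ca^{1/2}\lambda^2.
$$
With $a=\lambda^{1/4}$ this gives $\mathsf D(\rho_k,\rho'-s_\lambda)\le o(\lambda^2)$. Since $\epsilon$ is arbitrary, the proposition follows. ∎

### 5.4. Summary

Combining (2.2), Corollary 5.2 and Propositions 5.3, 3.1 and 2.2, we obtain the main result.

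**Theorem 5.4.** *Under the assumptions of Section 1.1:*

*(i) As $N\to\infty$,*
$$
\mathsf E_N=N^2\mathcal E^{\rm TF}+B^{3/2}\int e(\nu(x))\,dx+o(N^{3/2}),
$$
*where $e$ is the continuous function (3.2).*

*(ii) The Dirac term never gives the correct coefficient:*
$$
\int e(\nu)\,dx<-\frac12\int X(\nu)\,dx.
$$

**Remark 5.5.** (i) At integer fillings $e$ is explicit. For example, $e(1)=-(2\pi)^{-1}\sqrt{\pi/8}$.

(ii) At fractional fillings $e$ is characterized by a variational problem, which we do not solve. In particular, we prove nothing about cusps of $e$ or about a spectral gap.

## 6. Related topics

### 6.1. Local structure of ground states

**Theorem 6.1.** *Let $\Psi_N$ be normalized states with $\langle\mathbf H_N\rangle\le\mathsf E_N+o(N^{3/2})$, and let $\omega_x$ be any of their local limits. For almost every $x$, with $n=\lfloor\nu(x)\rfloor$:*

*(i) the levels below $n$ are full and the levels above $n$ are empty;*

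*(ii) the level $n$ has filling $\nu(x)-n$, and its state minimizes the energy (3.1) at this filling.*

*Proof.* By Proposition 5.1, estimate (4.1) and Theorem 5.4, $\int\mathfrak e\le\int e(\nu)$. By Corollary 5.2, $\mathfrak e\ge e(\nu)$ pointwise. So equality holds almost everywhere, and this is the assertion. ∎

### 6.2. Thermodynamic limit

**Theorem 6.2.** *Let $\Omega$ be a bounded measurable set with $|\Omega|>0$, and let $0\le f\le1$. Put $s=(f/2\pi)\mathbf 1_{\lambda\Omega}$ and $N_\lambda=\lfloor\int s\rfloor$. The infimum of $\langle J(s)\rangle$ over normalized states in $\bigwedge^{N_\lambda}\operatorname{Ran}\Pi_n$ equals*
$$
\lambda^2|\Omega|\,\varepsilon_n(f)+o(\lambda^2),\qquad\varepsilon_n(f)=c_n(f)-\tfrac12f^2X_{nn}.
$$

*Proof.* The case $f=0$ is trivial, so let $f>0$.

Proposition 5.1 uses only that $\nu$ is bounded and compactly supported. Apply it with $\nu=f\mathbf 1_\Omega$ and $\Pi'=\Pi_n$. Then $\mathfrak e\ge\varepsilon_n(f)$ on $\Omega$ and $\mathfrak e\ge0$ elsewhere, which is the lower estimate.

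For the upper estimate, repeat Sections 4.3, 5.2 and 5.3 with the single level $n$, the profile $f\mathbf 1_\Omega$, and no term $\mathcal T$. Take $\mathcal U=\Omega$, and let $x_0$ be any point outside $\overline\Omega$. ∎

**Problem 6.3.** (i) Improve the remainder in (1.5) to $O(N^{3/2-\delta})$.

(ii) Decide whether the Hartree–Fock energy exceeds $\mathsf E_N$ by a term of order $N^{3/2}$. Theorem 5.4(ii) does not answer this, since a Slater determinant may break translation invariance locally.

## Appendix. Fermionic states

A *state over* a Hilbert space means a gauge-invariant state on its CAR algebra; see [BR, Section 5.2]. Its density matrix $0\le\gamma\le1$ and its connected part $\kappa$ are defined by $\langle v,\gamma u\rangle=\omega(a^*(u)a(v))$ and
$$
\kappa(u,u';v,v')=\omega\big(a^*(u)a^*(u')a(v')a(v)\big)-\langle v,\gamma u\rangle\langle v',\gamma u'\rangle+\langle v',\gamma u\rangle\langle v,\gamma u'\rangle.
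$$
The form $\kappa$ is bounded by $3$ on unit vectors. With $\mathsf n(u)=a^*(u)a(u)$,
$$
\omega(\mathsf n(u)\mathsf n(v))-\omega(\mathsf n(u))\,\omega(\mathsf n(v))=\kappa(u,v;u,v)+\langle v,\gamma u\rangle\langle u,(1-\gamma)v\rangle.\tag{A.1}
$$
For a trace class operator $Y$, $\operatorname{Var}(Y)$ denotes the variance of its second quantization. Its square root is a seminorm bounded by the trace norm.

We use the following standard facts.

1. Each $0\le\gamma\le1$ defines a quasi-free state, for which $\kappa=0$.
2. States over the summands of an orthogonal sum have a product [AM]. By gauge invariance, its $\gamma$ and $\kappa$ are the direct sums of those of the factors.
3. An isometry $I$ pulls states back by $a(u)\mapsto a(Iu)$. The new density matrix is $I^*\gamma I$, and the new $\kappa$ has $I$ applied to each argument.
4. If $\gamma u=0$ or $\gamma u=u$, then $\kappa$ vanishes whenever one of its arguments is $u$. Indeed, $a(u)$, respectively $a^*(u)$, annihilates the state.
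5. If $\operatorname{Tr}\gamma<\infty$, the state is a mixture of states with fixed particle numbers in Fock space.

## Comments

The closest earlier result is that of Lieb, Solovej and Yngvason [LSY]. They proved the leading term of (1.5) and estimated the exchange-correlation energy without computing it. Leading-order results with several filled levels were also obtained by Périce [Pe]. To my knowledge the second term was not known.

The division of a dot into compressible and incompressible regions is described in [CSG]. Local density approximations built on fractional quantum Hall energies, such as those estimated by Laughlin [La], were proposed in [FGV, HLJ]. Theorem 5.4 justifies this approximation for the ground state energy at order $N^{3/2}$.

The splitting (2.2), and the use of the gap between the two estimates to control excitations, follow [Iv]. There, as in [Ba, GS], the indirect energy is given by the Dirac term when the field is not too strong. Recent work on correlation energies [CHN, BLPS] concerns smaller corrections to a reference Slater determinant. In the present regime the correction to the Dirac term has the same order as that term.

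Several other ideas are borrowed. Lower bounds through stationary local limits were developed for classical gases in [SS, PS], and the energy of a stationary process was expressed through its pair correlation in [Le]. Localization and products of local states are used for the local density approximation in [LLS]. The measure $S$ is the projected structure factor of [GMP], and Proposition 3.1(iv) is the instability found in [FPA].
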